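# Free actions of Artin groups on finite-dimensional CAT(0) complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Artin groups need not act geometrically on CAT(0) spaces. We show that for many of them the obstruction disappears if one gives up cocompactness and local compactness. Every Artin group with no parabolic subgroup of type $A_4$, $B_4$, $D_4$, $F_4$ or $H_3$ acts freely, properly and by semisimple isometries on a finite-dimensional CAT(0) complex. This covers all $2$-dimensional and all even Artin groups. The same conclusion holds for the known counterexample to the CAT(0) conjecture. The proof extends Yang–Baxter representations from a braid subgroup to the whole Artin group.

## 1. Introduction

Let $\Gamma$ be a finite simplicial graph with vertex set $S$, whose edges carry integer coefficients $m_{ab}\geq 2$. We put $m_{ab}=\infty$ when $a$ and $b$ are not adjacent. The Artin group $A_\Gamma$ is generated by $S$, with one relation
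$$\underbrace{aba\cdots}_{m_{ab}}=\underbrace{bab\cdots}_{m_{ab}}$$
for each edge. Making the generators involutions gives the Coxeter group $W_\Gamma$.

A subset $T\subseteq S$ generates a *standard parabolic subgroup* $A_T$, which is the Artin group of the subgraph spanned by $T$ [vdL]. Its conjugates are called *parabolic*. They are *spherical* if $W_T$ is finite, and the *dimension* of $A_\Gamma$ is the largest size of such a $T$.

Two conjectures have guided much of the work on the geometry of these groups. They appear together as Conjecture 1.2 of [Vas].

**Conjecture 1.1.** Let $A_\Gamma$ be an Artin group.

1. $A_\Gamma$ acts properly and cocompactly on a CAT(0) space.
2. If $A_\Gamma$ is irreducible and not cyclic, then $A_\Gamma/Z(A_\Gamma)$ is acylindrically hyperbolic.

Vaskou proved (2) in dimension $2$ [Vas]. Statement (1) holds for right-angled Artin groups [CD], for some $2$-dimensional ones [BM, BC, Hae], and for braid groups on at most seven strands [HKS, Jeo]. It is false in general: a counterexample on $116$ generators is constructed in [OAI]. One is therefore led to ask how much of (1) survives.

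The *CAT(0) dimension* of a group is the least dimension of a complete CAT(0) space on which it acts properly by semisimple isometries (see [Bri2, BC]). Its finiteness is a real restriction. For instance, mapping class groups of closed surfaces of genus at least $3$ have no such action in any dimension [Bri3].

**Question 1.2.** Does every Artin group have finite CAT(0) dimension?

Throughout, a *CAT(0) complex* is a CAT(0) piecewise Euclidean polyhedral complex with finitely many isometry types of cells. It is complete and finite-dimensional, but need not be locally finite. All actions on complexes are by cellular isometries.

**Theorem A.** *Suppose that $A_\Gamma$ has no standard parabolic subgroup of type $A_4$, $B_4$, $D_4$, $F_4$ or $H_3$. Then $A_\Gamma$ acts freely, properly and by semisimple isometries on a CAT(0) complex.*

The theorem answers Question 1.2 for:

- all Artin groups of dimension $2$;
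- all Artin groups of dimension $3$ without a parabolic subgroup of type $H_3$;
- all Artin groups with no coefficient $3$, in any dimension, and in particular all even Artin groups.

Following [HH], we say that $A_\Gamma$ is of *type ABI* if each of its irreducible spherical standard parabolic subgroups has type $A_n$, $B_n$ or $I_2(m)$. Recall that $A_\Gamma$ is of *type FC* if every complete subgraph of $\Gamma$ is spherical.

**Theorem B.** *The conclusion of Theorem A also holds for:*

1. *every Artin group of type ABI that is of type FC;*
2. *every Artin group of type ABI whose Deligne complex is CAT(0) for the Moussong metric;*
3. *the Artin group of [OAI] that has no geometric CAT(0) action.*

By (3), Question 1.2 is strictly weaker than Conjecture 1.1.(1), already among Artin groups. By (2), the conjecture of Charney and Davis that Deligne complexes are CAT(0) implies a positive answer in type ABI.

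The Deligne complex has infinite point stabilisers, namely the spherical parabolic subgroups. Our task is to find a second CAT(0) complex, acted on by the whole group, on which these subgroups act freely. This step requires no curvature assumption.

**Proposition C.** *Every Artin group of type ABI acts on a finite product of extended Euclidean buildings in such a way that each spherical parabolic subgroup acts freely.*

These results fall short of a full answer to Question 1.2. We do not treat parabolic subgroups of types $D$, $E$, $F$ and $H$, and we prove no new case of the Charney–Davis conjecture. The actions are proper in the sense of [BH, I.8.2]. We do not claim that they are metrically proper.

For a braid group, Proposition C follows from Krammer's work on the Lawrence–Krammer representation [Kra]. Paris extended that representation to all simply laced Artin groups [Par], but his extension is infinite-dimensional outside spherical type.

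We use instead the description of the representation by an $R$-matrix, due to Jackson and Kerler [JK]. We attach an $R$-matrix to every root that is congruent modulo $5$ to a root of a chosen braid subgroup, and the identity to all other roots. The idea of letting some crossings act trivially comes from virtual braid groups and virtual Artin groups [BPT]. The passage to a finite quotient is inspired by the canonical completion of Haglund and Wise [HW].

Section 2 collects facts on complexes, buildings and the Lawrence–Krammer representation. Section 3 provides complexes with spherical stabilisers. Section 4 proves Proposition C, and Section 5 deduces the two theorems.

## 2. Preliminaries

An isometric action is *proper* if every point has a ball $B$ around it such that $gB\cap B\neq\emptyset$ for only finitely many $g$. An isometry is *semisimple* if its displacement function attains its infimum.

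**Lemma 2.1.** *A free action on a CAT(0) complex is proper and by semisimple isometries.*

**Proof.** Every cellular isometry of a connected polyhedral complex with finitely many shapes is semisimple [Bri1].

Let $x$ be a point, lying in the interior of a cell $c$. Since there are finitely many shapes, there is $\varepsilon>0$ such that every cell meeting $B(x,\varepsilon)$ contains $c$ [BH, Chapter I.7]. If $d(x,gx)<\varepsilon$, then $gc\supseteq c$, so $gc=c$. Thus $g$ fixes the barycentre of $c$, and $g=1$. Hence the translates of $B(x,\varepsilon/2)$ are pairwise disjoint. $\square$

Let $K=\mathbf Q(q,z)$ be the field of rational functions in two variables. Viewing its elements as functions of $q$, let $\nu_0$ and $\nu_\infty$ be their orders of vanishing at $0$ and at $\infty$.

**Definition 2.2.** Let $E$ be a finite-dimensional vector space over $K$. An element $g\in GL(E)$ is **bounded** if $\nu_0$ and $\nu_\infty$ are bounded below on the matrix entries of all the powers $g^k$, $k\in\mathbf Z$.

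This does not depend on the basis. Boundedness passes to powers of $g$, to invariant subspaces, and to quotients by invariant subspaces.

Each of the two valuations gives an action of $GL(E)$ on an extended Bruhat–Tits building. This is the product of the Euclidean building of $SL(E)$ with a line, on which $g$ translates by the valuation of $\det g$. It is a CAT(0) complex, and the valuation is bounded below on the matrix entries of any point stabiliser (see [AB, Section 6.9 and Chapter 11]). We write $\mathcal B(E)$ for the product of the two extended buildings. Thus:

$$\text{an element of } GL(E) \text{ that fixes a point of } \mathcal B(E) \text{ is bounded.}\tag{2.1}$$

Write $\mathrm{Br}_n$ for the braid group on $n\geq2$ strands, with standard generators $\sigma_1,\dots,\sigma_{n-1}$. Its Lawrence–Krammer representation $\lambda_n$ is given by matrices over $\mathbf Z[u^{\pm1},t^{\pm1}]$, where $u$ is Krammer's variable $q$. We need two results about it.

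**Theorem 2.3** ([Kra, Theorem 6.1]). *Let $x\in \mathrm{Br}_n$, and let $k$ and $l$ be the lowest and highest exponents of $t$ in $\lambda_n(x)$. The length of $x$ with respect to the simple braids and their inverses is $\max(l-k,l,-k)$.*

**Theorem 2.4** ([JK]). *Let $V$ be the graded $K$-vector space with basis $v_0,v_1,\dots$, where $v_i$ has degree $i$. There is a degree-preserving automorphism $\check R$ of $V\otimes V$ with the following properties.*

1. *Letting $\sigma_i$ act by $\check R$ on the factors $i$ and $i+1$ defines a representation of $\mathrm{Br}_n$ on $V^{\otimes n}$.*
2. *The part $V_n$ of $V^{\otimes n}$ of total degree $2$ has a subrepresentation isomorphic to $\lambda_n$, with $u=z^2$ and $t=\pm q^{-2}$.*

The sign of $t$ depends on conventions and plays no role here. Note that $V_n$ is finite-dimensional and is invariant under permutations of the tensor factors.

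**Lemma 2.5.** *No non-trivial braid acts on $V_n$ as a bounded element.*

**Proof.** Suppose that $x$ acts as a bounded element. By Theorem 2.4.(2), the exponents of $t$ in the matrices $\lambda_n(x^k)$ are bounded above and below, uniformly in $k$. By Theorem 2.3, the powers of $x$ have bounded length with respect to a finite generating set. So $x$ has finite order. Braid groups are torsion-free, hence $x=1$. $\square$

## 3. Complexes with spherical stabilisers

**Definition 3.1.** A **Deligne model** for $A_\Gamma$ is a CAT(0) complex with an action of $A_\Gamma$ such that:

1. every point stabiliser is contained in a spherical parabolic subgroup;
2. every spherical parabolic subgroup fixes a vertex.

The natural candidate is the (modified) Deligne complex $D_\Gamma$ of [CD]. It is the geometric realisation of the poset of cosets $gA_T$ with $T$ spherical. Conditions (1) and (2) hold by construction, so only curvature is at issue.

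For spherical $T$, let $L_T$ be the link of the vertex $A_T$ in the Deligne complex of $A_T$, with its Moussong metric.

**Theorem 3.2.**

1. *([CD]) If $A_\Gamma$ is of type FC, then $D_\Gamma$ is CAT(0) for its cubical metric.*
2. *([CD, Section 4.4], [Cha1]) If $L_T$ is CAT(1) for every irreducible spherical $T\subseteq S$, then $D_\Gamma$ is CAT(0) for the Moussong metric.*
3. *The link $L_T$ is CAT(1) when $|T|\leq2$ [CD], when $T$ has type $A_3$ [Cha2], and when $T$ has type $B_3$ [GH].*

We also need to combine models built from different metrics.

**Lemma 3.3.** *Let $S=S_1\cup S_2$, and suppose that $A_{S_1}$ and $A_{S_2}$ have Deligne models. Then $A_\Gamma$ has one in each of the following cases.*

1. *The sets $S_1$ and $S_2$ are disjoint, and $m_{ab}=2$ for all $a\in S_1$ and $b\in S_2$.*
2. *The set $S_0=S_1\cap S_2$ is spherical, and $m_{ab}=\infty$ for all $a\in S_1\setminus S_0$ and $b\in S_2\setminus S_0$.*

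**Proof.** Let $X_1$ and $X_2$ be the two models. In case (1), the spherical parabolic subgroups of $A_\Gamma$ are the products of those of the two factors. So $X_1\times X_2$ is a model.

In case (2) we have $A_\Gamma=A_{S_1}*_{A_{S_0}}A_{S_2}$. Choose vertices $x_i\in X_i$ fixed by $A_{S_0}$. Start with the disjoint union of the two spaces $A_\Gamma\times_{A_{S_i}}X_i$. For each coset $gA_{S_0}$, join $[g,x_1]$ to $[g,x_2]$ by an edge of length $1$.

The resulting complex consists of CAT(0) pieces joined by segments in the pattern of the Bass–Serre tree. It is therefore CAT(0) [BH, Chapter II.11], and it has finitely many shapes.

The stabiliser of an interior point of a new edge is conjugate to $A_{S_0}$. Every other point stabiliser is conjugate to a point stabiliser for the action of $A_{S_i}$ on $X_i$. Finally, each spherical subset of $S$ lies in $S_1$ or in $S_2$, so the subgroup it generates fixes a vertex. $\square$

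## 4. Extending representations of parabolic subgroups

This section proves Proposition C.

**Strategy.** We first consider *simply laced* Artin groups, those in which every $m_{ab}$ equals $2$ or $3$. Given a braid parabolic subgroup, we construct a finite-dimensional representation of the whole group from which $V_n$ can be recovered. We then reduce the general case to this one by unfolding the defining graph.

### 4.1. The simply laced case

Let $A_\Gamma$ be simply laced. Its root lattice $Q$ is the free abelian group with basis $(\alpha_a)_{a\in S}$. It carries the symmetric bilinear form given by
$$(\alpha_a,\alpha_a)=2,\qquad (\alpha_a,\alpha_b)=\begin{cases}0&\text{if } m_{ab}=2,\\-1&\text{if } m_{ab}=3.\end{cases}$$
The group $W_\Gamma$ preserves this form, with $a$ acting by $\beta\mapsto\beta-(\alpha_a,\beta)\alpha_a$. Put $\overline Q=Q/5Q$, and let $\overline W$ be the image of $W_\Gamma$ in the finite group $GL(\overline Q)$.

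Fix a subset $F=\{a_1,\dots,a_{n-1}\}\subseteq S$ of type $A_{n-1}$, numbered in the usual way, so that $A_F=\mathrm{Br}_n$. Its roots are
$$\beta_{ij}=\alpha_{a_i}+\dots+\alpha_{a_{j-1}},\qquad \beta_{ji}=-\beta_{ij}\qquad(1\leq i<j\leq n).$$
Their images in $\overline Q$ are pairwise distinct. We call these images the **visible** vectors, and denote them by the same symbols. In particular $W_F$, the symmetric group on $n$ letters, embeds in $\overline W$.

The scalar product of two roots of $F$ lies in $\{-2,\dots,2\}$. It is therefore determined by its class modulo $5$.

Let $R$ be $\check R$ followed by the exchange of the two tensor factors. For $i\neq j$, let $R_{ij}\in GL(V_n)$ act as $R$ on the factors $i$ and $j$, taken in this order. Operators with disjoint pairs of indices commute. The braid relation for $\check R$ is equivalent to the Yang–Baxter equation
$$R_{ij}R_{ik}R_{jk}=R_{jk}R_{ik}R_{ij}\qquad(i,j,k\text{ distinct}).\tag{4.1}$$
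For $\beta\in\overline Q$, define
$$R(\beta)=\begin{cases}R_{ij}&\text{if }\beta=\beta_{ij},\\ \mathrm{id}&\text{if }\beta\text{ is not visible.}\end{cases}$$

**Lemma 4.1.** *Let $\beta,\gamma\in\overline Q$.*

1. *If $(\beta,\gamma)=0$, then $R(\beta)R(\gamma)=R(\gamma)R(\beta)$.*
2. *If $(\beta,\gamma)=-1$ and $(\beta,\beta)=(\gamma,\gamma)=2$, then*
$$R(\beta)R(\beta+\gamma)R(\gamma)=R(\gamma)R(\beta+\gamma)R(\beta).$$

**Proof.** (1) We may assume that both vectors are visible. They are then the images of orthogonal roots of $F$. In type $A$, orthogonal roots have disjoint pairs of indices, so the operators commute.

(2) If at most one of $\beta$, $\gamma$ and $\beta+\gamma$ is visible, the two sides are clearly equal. Suppose that at least two are visible.

We claim that $\beta$ and $\gamma$ are both visible. Indeed, suppose that $\beta$ and $\beta+\gamma$ are. They are the images of roots of $F$ whose scalar product is congruent to $1$, hence equal to $1$. The difference of two such roots is a root of $F$, so $\gamma$ is visible. The case where $\gamma$ and $\beta+\gamma$ are visible is symmetric.

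Thus $\beta$ and $\gamma$ are the images of roots of $F$ with scalar product $-1$. After possibly exchanging them, $\beta=\beta_{ij}$ and $\gamma=\beta_{jk}$ with $i,j,k$ distinct. Then $\beta+\gamma=\beta_{ik}$, and the required identity is (4.1). $\square$

Let $E_F=V_n\otimes K[\overline W]$, a finite-dimensional vector space. For $a\in S$, define an invertible operator on $E_F$ by
$$\rho_F(a)(v\otimes[w])=R(w^{-1}\alpha_a)\,v\otimes[aw].\tag{4.2}$$

**Lemma 4.2.** *Formula (4.2) defines a representation $\rho_F\colon A_\Gamma\to GL(E_F)$.*

**Proof.** Fix distinct $a,b\in S$ and $w\in\overline W$. Put $\beta=w^{-1}\alpha_a$ and $\gamma=w^{-1}\alpha_b$.

If $m_{ab}=2$, then $b\alpha_a=\alpha_a$, and so
$$\rho_F(a)\rho_F(b)(v\otimes[w])=R(\beta)R(\gamma)v\otimes[abw].$$
By Lemma 4.1.(1), this expression is symmetric in $a$ and $b$.

If $m_{ab}=3$, then $a\alpha_b=\alpha_a+\alpha_b$ and $ab\alpha_a=\alpha_b$. Hence
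$$\rho_F(a)\rho_F(b)\rho_F(a)(v\otimes[w])=R(\gamma)R(\beta+\gamma)R(\beta)v\otimes[abaw].$$
By Lemma 4.1.(2), this expression is also symmetric in $a$ and $b$. $\square$

**Lemma 4.3.** *Let $F'\subseteq S\setminus F$ satisfy $m_{ab}=2$ for all $a\in F$ and $b\in F'$. Let $g=xy$, where $x\in A_F\setminus\{1\}$ and $y\in A_{F'}$. Then $\rho_F(g)$ is not bounded.*

**Proof.** The elements $x$ and $y$ commute, and $x$ has infinite order. Replacing $g$ by a power, we may assume that $x$ and $y$ have trivial image in $\overline W$. Both then preserve the subspace $V_n\otimes[1]$. We compute their actions on it.

Let $w$ lie in the image of $W_{F'}$, and let $b\in F'$. The vector $w^{-1}\alpha_b$ is orthogonal to every visible vector, whereas its scalar product with itself is $2$. So it is not visible. By (4.2), $y$ acts trivially on $V_n\otimes[1]$.

The subspace $V_n\otimes K[W_F]$ is invariant under $A_F$. Define a map $p$ from this subspace to $V_n$ by $p(v\otimes[w])=wv$, where $W_F$ permutes the tensor factors. For $w\in W_F$ we have $wR(w^{-1}\alpha_{a_i})=R_{i,i+1}\,w$. Therefore
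$$p\big(\rho_F(a_i)(v\otimes[w])\big)=(i\ \ i{+}1)\,R_{i,i+1}\,wv=\sigma_i\cdot p(v\otimes[w]).$$
So $p$ is $A_F$-equivariant. It restricts to an isomorphism from $V_n\otimes[1]$ to $V_n$.

Consequently $g$ acts on $V_n\otimes[1]$ as the non-trivial braid $x$ acts on $V_n$. Lemma 2.5 finishes the proof. $\square$

### 4.2. Unfolding

Now let $A_\Gamma$ be arbitrary. We use an unfolding of the kind introduced by Crisp [Cri] and Paris [Par]. In this subsection, *diagram* means Coxeter diagram, in which two generators are joined when their coefficient is at least $3$.

**Theorem 4.4** ([Cri]). *The following maps are injective homomorphisms.*

1. *The map from type $I_2(m)$ to type $A_{m-1}$ that sends the two generators to $\prod_{i\text{ odd}}\sigma_i$ and $\prod_{i\text{ even}}\sigma_i$.*
2. *The map from type $B_n$ to type $A_{2n-1}$ given by $b_0\mapsto\sigma_n$ and $b_i\mapsto\sigma_{n-i}\sigma_{n+i}$ for $1\leq i<n$. Here $b_0,\dots,b_{n-1}$ are numbered along the diagram, with $m_{b_0b_1}=4$.*

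**Lemma 4.5.** *There are a simply laced Artin group $A_{\widetilde\Gamma}$ and a homomorphism $\varphi\colon A_\Gamma\to A_{\widetilde\Gamma}$ with the following property.*

*Let $T\subseteq S$, and let $U$ be a component of the diagram of $T$, of type $A_n$, $B_n$ or $I_2(m)$. Then there are disjoint, mutually commuting sets $F,F'$ of generators of $A_{\widetilde\Gamma}$, with $F$ of type $A$, such that:*

1. *$\varphi(A_T)\subseteq A_F\times A_{F'}$ and $\varphi(A_{T\setminus U})\subseteq A_{F'}$;*
2. *the composition $A_U\to A_F\times A_{F'}\to A_F$ is injective.*

**Proof.** Choose a positive integer $N$ divisible by $m_{ab}-1$ whenever $m_{ab}$ is finite. For each $a\in S$, take a set $\widetilde a$ with $N$ elements. We define a simply laced diagram on the disjoint union of these sets.

There are no edges inside any $\widetilde a$. There are none between $\widetilde a$ and $\widetilde b$ if $m_{ab}\in\{2,\infty\}$.

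Suppose that $m=m_{ab}$ is finite and at least $3$. Take two paths with $m-1$ vertices each. Colour both alternately by $a$ and $b$, one starting with $a$ and the other with $b$. Together they have $m-1$ vertices of each colour. We identify $\widetilde a\sqcup\widetilde b$ with the vertex set of $N/(m-1)$ disjoint copies of this pair of paths, respecting colours, and use their edges.

Let $\varphi(a)$ be the product of the pairwise commuting generators in $\widetilde a$. The relations with coefficient $2$ are clearly respected. The others can be checked on each path separately, where they hold by Theorem 4.4.(1). So $\varphi$ is a homomorphism.

Let $\widetilde T$ and $\widetilde U$ be the subdiagrams lying over $T$ and $U$. Then $\widetilde U$ is a union of components of $\widetilde T$. An edge with coefficient $3$ is covered by a perfect matching. We can therefore choose a component $F$ of $\widetilde U$ as follows.

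- If $U$ has type $A_n$, every component is a copy of $U$. We choose any one.
- If $U$ has type $I_2(m)$, every component has type $A_{m-1}$. We choose any one.
- If $U$ has type $B_n$, take a three-vertex path over the edge $b_0b_1$ whose middle vertex lies over $b_0$. Each of its ends continues by a path over $b_1,\dots,b_{n-1}$. We choose the resulting component, which has type $A_{2n-1}$.

Put $F'=\widetilde T\setminus F$. Statement (1) holds by construction. The composition in (2) is an isomorphism in the first case, and is one of the maps of Theorem 4.4 in the other two. $\square$

**Proof of Proposition C.** Let $A_\Gamma$ be of type ABI, and let $\varphi$ be given by Lemma 4.5. Put
$$Y=\prod_F\mathcal B(E_F),$$
where $F$ ranges over the finitely many sets of generators of $A_{\widetilde\Gamma}$ of type $A$. The group $A_\Gamma$ acts on the factor $\mathcal B(E_F)$ through $\rho_F\circ\varphi$.

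Let $g\neq1$ belong to a spherical parabolic subgroup. After conjugating, we may assume that $g\in A_T$ with $T$ spherical. The group $A_T$ is the direct product of the groups $A_U$, where $U$ runs over the components of the diagram of $T$. Choose $U$ such that $g$ has a non-trivial coordinate in $A_U$.

By hypothesis, Lemma 4.5 applies to $T$ and $U$. It gives $\varphi(g)=xy$ with $x\in A_F\setminus\{1\}$ and $y\in A_{F'}$. By Lemma 4.3, $\rho_F(\varphi(g))$ is not bounded. By (2.1), $g$ fixes no point of $\mathcal B(E_F)$, and hence no point of $Y$. $\square$

## 5. Proof of the main theorems

**Proposition 5.1.** *An Artin group of type ABI that has a Deligne model acts freely, properly and by semisimple isometries on a CAT(0) complex.*

**Proof.** Let $X$ be a Deligne model, and let $Y$ be given by Proposition C. Then $X\times Y$ is a CAT(0) complex, on which the group acts diagonally.

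Suppose that $g$ fixes a point $(x,y)$. Since it fixes $x$, it lies in a spherical parabolic subgroup. Since it also fixes $y$, it is trivial. So the action is free, and Lemma 2.1 gives the other two properties. $\square$

**Proof of Theorem A.** Every connected spherical diagram with at least four vertices contains one of $A_4$, $B_4$, $D_4$, $F_4$ and $H_3$. So each irreducible spherical subset of $S$ has at most two elements, or has type $A_3$ or $B_3$. In particular $A_\Gamma$ is of type ABI. By Theorem 3.2.(2) and (3), the complex $D_\Gamma$ with its Moussong metric is a Deligne model. We conclude by Proposition 5.1. $\square$

**Proof of Theorem B.** In case (1), the cubical Deligne complex is a Deligne model by Theorem 3.2.(1). In case (2), a model is given by hypothesis. In both cases Proposition 5.1 applies.

For (3), we recall how the group of [OAI] is built. One starts with the Artin group $H=\langle a,b,c\rangle$ whose three coefficients equal $3$, and forms its direct product with a free group $\langle d,e\rangle$. One then attaches three copies of $\mathrm{Br}_{40}$ by amalgamation. The first two generators of each copy are identified with one of the pairs $(a,b)$, $(b,c)$ and $(c,a)$.

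Every spherical set of generators lies in $H\times\langle d,e\rangle$ or in one of the braid groups. Its components therefore have type $A$, so the group is of type ABI.

By Theorem 3.2, the groups $H$, $\langle d,e\rangle$ and $\mathrm{Br}_{40}$ have Deligne models. The three amalgamations are over spherical standard parabolic subgroups of type $A_2$. One application of Lemma 3.3.(1) and three of Lemma 3.3.(2) give a Deligne model for the whole group. Proposition 5.1 completes the proof. $\square$
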